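\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}
\newtheorem{rmk}[Theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ends}{Ends}
\DeclareMathOperator{\dv}{div}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\an}{\mathrm{an}}

\title{Uniqueness of non-abelian Lubin-Tate theory for curves}
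\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a complete algebraically closed non-Archimedean field of any characteristic. Let $X$ be an analytic curve over $C$ whose stable reduction is a tree of projective curves with more than two ends, and let $G$ be a closed cocompact group of automorphisms of $X$. We prove that if the cohomology of $X$ is an admissible representation of $G$, then $X$ is a quotient of the Lubin-Tate tower for $\GL_2(F)$ for some local field $F\subset C$, and $G$ modulo a finite subgroup lies between $\PSL_2(F)$ and $\PGL_2(F)$. The group $G$ is not assumed to be linear or to be a Lie group.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-Archimedean local field and let $B$ be the quaternion division algebra over $F$. The Lubin-Tate tower for $\GL_2(F)$ is a tower of analytic curves whose cohomology contains both the Jacquet-Langlands correspondence and the local Langlands correspondence~\cite{Car}. For odd residue characteristic, Weinstein~\cite{W09} built a substitute for this tower by hand. He placed projective curves at the vertices of a tree, glued them along the edges, and found both correspondences in the cohomology of the resulting stable curve. In~\cite{W16} he showed that the same curves, up to inseparable maps, make up the semistable reduction of the tower. Pieces of the reduction have since been found for other groups; see for instance~\cite{BW,IT,Oni}.

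The gluing asks very little of the group. It needs only an action on a locally finite tree, together with suitable curves on which the vertex stabilizers act. Many groups act on trees in much the same way as $\SL_2(F)$: the other groups of rank one over local fields, complete Kac-Moody groups of rank two over finite fields, and the groups of Burger and Mozes~\cite{BM}. For example, the tree of the unramified group $\SU_3(F)$ has vertices of valency $q^3+1$ and $q+1$. Placing the Hermitian curve at the former and the projective line at the latter gives a stable curve with an action of $\SU_3(F)$. One would like to know which stable curves of this sort are reductions of analytic curves carrying the same action. Each would be a candidate for a new non-abelian Lubin-Tate theory.

We prove that there are no new ones. The admissibility of the cohomology already forces the curve to come from the Lubin-Tate tower. The local field and the quaternion algebra are not part of the hypothesis; they are recovered from the curve.

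The closest earlier results assume a good part of this conclusion. Berkovich~\cite{Ber95} determined the automorphisms of Drinfeld's half-plane. Scholze and Weinstein~\cite[\S7.3]{SW} showed that its $\GL_2(F)$-equivariant finite \'etale coverings come from Drinfeld's tower, for $p$-adic $F$; there the field, the group and the map to the half-plane are given. Caprace and De Medts~\cite{CDM} recognized $\PGL_2(F)$ among boundary-transitive groups of tree automorphisms, assuming that the stabilizer of an end is metabelian. Over the complex numbers, Nadel~\cite{Nad} and Frankel~\cite{Fra} recognized symmetric domains from their automorphisms. They start from the fact that the automorphism group is a Lie group. We have no such fact to start from, and most of our work goes into producing vector fields without it.

\subsection{The Lubin-Tate curves}
Let $C$ be an algebraically closed field, complete for a nontrivial non-Archimedean valuation $v=-\log|\cdot|$. Let $\ell$ be a prime invertible in its residue field. Analytic spaces are those of Berkovich.

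Suppose that $F\subset C$ is a local field, that is, a non-discrete locally compact subfield. Let $M$ be a connected component of the Lubin-Tate curve at infinite level over $C$. It carries an action of $\SL_2(F)\times B^1$, where $B^1$ is the group of elements of reduced norm one. By the isomorphism between the Lubin-Tate and Drinfeld towers~\cite{FGL,SW}, the quotient $M/B^1$ is Drinfeld's half-plane
$$\Omega_F=\PP^{1,\an}_C\smallsetminus\PP^1(F).$$
For an open subgroup $H\subset B^1$, put $\Sigma_H=M/H$. This is a finite \'etale covering of $\Omega_F$, and the connected components of Drinfeld's coverings~\cite{Dri} are of this form. It is part of non-abelian Lubin-Tate theory~\cite{Car,Dat} that $H^1_c(\Sigma_H,\Ql)$ is an admissible representation of $\SL_2(F)$. This means that the invariants of every compact open subgroup are finite-dimensional.

\subsection{Statement of main theorem}

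\begin{defn}
A {\em stable analytic curve} is a smooth curve $X$ over $C$ which is the generic fiber of a separated admissible formal $\OO_C$-scheme $\XX$ with the following properties.
\begin{enumerate}
\item The special fiber is a reduced nodal curve whose irreducible components are smooth and proper.
\item Its dual graph $T$ is a tree.
\item For every vertex $y$ of $T$, the integer $K(y)=2g(y)-2+\mathrm{val}(y)$ is positive. Here $g(y)$ is the genus of the corresponding component $\XX_y$ and $\mathrm{val}(y)$ is the valency.
\end{enumerate}
A group of automorphisms of $X$ is {\em cocompact} if it has finitely many orbits on the vertices of $T$.
\end{defn}

The topological universal covering of any smooth projective curve of genus at least two is a stable analytic curve. The ends of $X$ are the same as the ends of $T$. We give $\Aut X$ the topology in which the pointwise stabilizers of finite unions of components $\XX_y$ form a basis of neighborhoods of $1$. If $\Aut X$ is cocompact, then it is locally compact (Prop.~\ref{topology}).

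\begin{Theorem}\label{main}
Let $X$ be a stable analytic curve over $C$ with more than two ends, and let $G\subset\Aut X$ be a closed cocompact subgroup. The following are equivalent.
\begin{itemize}
\item[(i)] $H^1_c(X,\Ql)$ is an admissible representation of $G$.
\item[(ii)] $G$ acts transitively on the ends of $X$.
\item[(iii)] There are a local field $F\subset C$, an open subgroup $H\subset B^1$ and an isomorphism $X\cong\Sigma_H$, such that the action of $G$ descends to $\Omega_F$ and its image lies between $\PSL_2(F)$ and $\PGL_2(F)$.
\end{itemize}
\end{Theorem}

The implication (iii)$\Rightarrow$(i) amounts to the known admissibility quoted above, and (i)$\Rightarrow$(ii) is easy. The substance is (ii)$\Rightarrow$(iii).

\begin{Cor}\label{groups}
Let $G$ be a locally compact group acting properly and cocompactly on a locally finite tree with more than two ends, and transitively on its ends. Suppose that $G$ also acts continuously, properly and cocompactly on a stable analytic curve $X$. Then $X$ is one of the curves $\Sigma_H$, and the quotient of $G$ by a compact normal subgroup lies between $\PSL_2(F)$ and $\PGL_2(F)$.
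\end{Cor}

Thus the stable curve for $\SU_3(F)$ described above has no equivariant smoothing over any $C$. In contrast, a stable curve of this kind built for $\SL_2(F)$ may have equivariant smoothings, and all of them come from the Lubin-Tate tower.

\begin{Cor}\label{typeI}
Let $Y$ be a smooth projective curve over $C$ whose stable reduction has a dual graph with first Betti number at least two. Let $X$ be the topological universal covering of $Y^{\an}$. Then either $X$ is one of the curves $\Sigma_H$, or the locally compact group $\Aut X$ is not of type~I.
\end{Cor}

In the second case the irreducible unitary representations of $\Aut X$ admit no reasonable classification, of Langlands type or any other.

\begin{rmk}
We do not know whether (ii) can be weakened to the condition that $G$ is non-discrete and fixes no end. Our method is special to dimension one.
\end{rmk}

\subsection{Outline of the proof}
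In \S\ref{automorphisms} we attach to an automorphism $u$ a function $\delta_u$ on $T$ which measures how close $u$ is to the identity, and we compute its Laplacian. The formula is a local Lefschetz formula in the spirit of Faltings~\cite{Fal}, and a relative of the Riemann-Hurwitz formula for the different function in~\cite{CTT}.

The main step is \S\ref{average}. There we average this formula over the stabilizer $P$ of an end, using a form of the mass transport principle of percolation theory~\cite{BLPS}. Informally, $X/P$ has genus at least one, which leaves no room for ramification. We deduce that the elliptic elements of $P$ act freely, and then that the slopes of their functions $\delta_u$ are uniformly bounded.

This bound replaces Lie theory. In \S\ref{fields} it allows us to rescale automorphisms tending to the identity, as in the classical work of H.~Cartan and Gleason, and so to attach a vector field to every end. In \S\ref{period} the ratios of these vector fields give a finite \'etale map $X\to\Omega_F$. The field $F$ comes from an elementary lemma proved in \S\ref{appendix}. In \S\ref{realization} we show that the covering $X\to\Omega_F$ belongs to the Lubin-Tate tower.

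\section{Automorphisms of stable analytic curves}\label{automorphisms}

Throughout, $X$ and $G$ are as in the first sentence of Thm.~\ref{main}.

\subsection{The skeleton}
We recall some standard facts; see~\cite{Ber90,BPR}. The tree $T$ embeds in $X$, its complement is a disjoint union of open discs, and there is a proper retraction $\tau\colon X\to T$. The preimage of an open edge is an open annulus, whose modulus is the length of the edge. By stability, $T$ is the set of points with no neighborhood isomorphic to an open disc, and its vertices are the points of positive genus or of valency at least three. Hence $\Aut X$ acts on $\XX$, and acts isometrically on $T$. By cocompactness, only finitely many lengths, valencies and genera occur. For a finite subtree $S$, the space $X_S=\tau^{-1}(S)$ is affinoid, and the supremum norm of a function on it is attained at a vertex of $S$.

A {\em piecewise linear} function on $T$ is understood to be continuous, with integer slopes and locally finitely many breaks. Its Laplacian $\Delta\psi(z)$ is the sum of its outgoing slopes at $z$. We put $K(z)=0$ if $z$ is not a vertex.

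A {\em parameter} at $z\in T$ is a coordinate on the annulus, if $z$ lies in an open edge. If $z$ is a vertex, it is a function $t$ near $z$ with $|t(z)|=1$ whose reduction is a separating element of the function field of $\XX_z$. For a nonzero vector field $w$, put $\rho_w(z)=v(w(t)/t)(z)$, which does not depend on the parameter $t$. For a nonzero function $h$ and a nonzero vector field $w$ we have the slope formulas
\begin{equation}\label{slope}
\Delta v(h)=-\tau_*\dv h,\qquad \Delta\rho_w=-K-\tau_*\dv w.
\end{equation}
If $h$ or $w$ is defined only on $X_S$, these hold in the interior of $S$.

\begin{lemma}\label{descent}
\mbox{}
\begin{itemize}
\item[(i)] Suppose that a piecewise linear function $\psi$ has negative slope in some direction at $z$, and that $\Delta\psi\leq0$ at all points in that direction at distance less than $R$ from $z$. Then $\psi(z')\leq\psi(z)-R$ for some $z'$ at distance $R$ from $z$.
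\item[(ii)] Let $S\subset S'$ be finite subtrees such that the interior of $S'$ contains the closed $R$-neighborhood of $S$. If $h\in\OO(X_{S'})$ satisfies $|h|\leq1$ and vanishes at a point $x\in X_S(C)$, then $|h|\leq e^{-R}$ on $X_S$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), follow the given direction. Whenever we arrive at a point with negative slope, the inequality $\Delta\psi\leq0$ provides another direction with negative slope. Negative slopes are at most $-1$.

For (ii), assume $h\neq0$ and apply (i) to $\psi=v(h)\geq0$. It gives $\psi\geq R$ at every point of $S$ where $\psi$ has a negative slope. If $\psi$ is constant on $S$, then $\tau(x)$ is such a point. Otherwise there are such points where $\psi$ is arbitrarily close to its minimum on $S$.
\end{proof}

\subsection{The depth of an automorphism}
Call $u\in\Aut X$ {\em elliptic} if it fixes a vertex of $T$. If $u$ fixes $z\in T$, it acts isometrically on the completed residue field $\mathcal H(z)$, and we put
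$$\delta_u(z)=\inf_{f\in\mathcal H(z)^\times}v(u^*f/f-1)\in[0,\infty].$$
If $u$ moves $z$, we put $\delta_u(z)=0$. At a fixed point, $e^{-\delta_u(z)}$ is the operator norm of $u^*-1$. Therefore, at points fixed by both $u$ and $u'$,
\begin{equation}\label{valuation}
\delta_{u^{-1}}=\delta_u,\qquad \delta_{uu'}\geq\min(\delta_u,\delta_{u'}),\qquad \delta_{[u,u']}\geq\delta_u+\delta_{u'}.
\end{equation}
Also $\delta_{gug^{-1}}(gz)=\delta_u(z)$ for all $g\in\Aut X$.

For $u\neq1$, let $\Phi_u\geq0$ be the image under $\tau_*$ of the divisor of fixed points of $u$ on $X$. Let $\XX_y^\circ$ be the complement of the nodes in $\XX_y$. If $u$ fixes the vertex $y$, let $L_u(y)$ be the alternating trace of $u$ on $H^*_c(\XX_y^\circ,\Ql)$. Put $L_u=0$ at all other points of $T$.

\begin{prop}\label{lefschetz}
Let $u\neq1$ be elliptic. Then $\delta_u$ is finite and piecewise linear, and
$$\Delta\delta_u=L_u-\Phi_u.$$
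At a vertex $y$ we have $\delta_u(y)>0$ if and only if $u$ acts trivially on $\XX_y$. In that case $L_u(y)=-K(y)$, all edges at $y$ are fixed, and $\delta_u(y)=v(u^*t/t-1)(y)$ for every parameter $t$ at $y$.
\end{prop}

\begin{proof}
Consider a fixed open edge with coordinate $t$, and put $h=u^*t/t-1$. Then $|h|\leq1$, and $h\neq0$ because $X$ is connected. Expansion in Laurent series shows that $\delta_u=v(h)$ on the edge. The zeros of $h$ are the fixed points of $u$ in the annulus. They are finite in number, since the fixed points are discrete in $X$. So the formula on the edge follows from~\eqref{slope}.

Now let $y$ be a fixed vertex, and let $\bar u$ be the induced automorphism of $\XX_y$. For a closed point $Q\in\XX_y$, let $t_Q$ lift a uniformizer at $Q$. We may take it to be a coordinate on the residue disc if $Q$ is not a node. If $Q$ is a node, it is a coordinate on the part of the annulus near $y$.

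Suppose $\bar u\neq1$, so that $\delta_u(y)=0$. Let $Q$ be a fixed point of $\bar u$ of multiplicity $n_Q$. If $Q$ is not a node, then $u^*t_Q-t_Q$ has $n_Q$ zeros in the residue disc. If $Q$ is a node, then along the corresponding edge $\delta_u=v(u^*t_Q/t_Q-1)$ starts from $0$ with slope $n_Q-1$. The other directions contribute nothing. Hence $\Delta\delta_u(y)+\Phi_u(y)$ equals $\sum n_Q$ minus the number of fixed nodes. This is $L_u(y)$ by the Lefschetz formula on $\XX_y$.

Suppose $\bar u=1$. Choose an \'etale coordinate $t$ on a smooth affine formal open subset of $\XX$ supported in $\XX_y$, and choose $\lambda\in C$ with $|\lambda|=|u^*t-t|(y)<1$. By formal \'etaleness, $u\equiv1$ modulo $\lambda$ on this subset. Thus $\delta_u(y)=v(\lambda)$, and $(u^*-1)/\lambda$ reduces to a nonzero rational vector field $\theta$ on $\XX_y$. Since $\theta$ kills no separating element, every parameter computes $\delta_u(y)$. If $Q$ is not a node, the order of $\theta$ at $Q$ is the number of fixed points in the residue disc. If $Q$ is a node, it is one more than the slope of $\delta_u$ along the corresponding edge. The sum of these orders is $2-2g(y)$, so $\Delta\delta_u(y)+\Phi_u(y)=-K(y)$.
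\end{proof}

\begin{prop}\label{topology}
\mbox{}
\begin{itemize}
\item[(i)] If $u$ acts trivially on $\XX_z$ for all vertices $z$ within distance $R$ of the vertex $y$, then $\delta_u(y)\geq R$.
\item[(ii)] We have $u\to1$ in $\Aut X$ if and only if $\delta_u\to\infty$ at every vertex. In that case $u^*\to1$ in operator norm on every $\OO(X_S)$.
\item[(iii)] The stabilizer of a vertex in $\Aut X$ is compact and open.
\end{itemize}
\end{prop}

\begin{proof}
In (i) we may assume $u\neq1$. Then $\Delta\delta_u\leq0$ within distance $R$ of $y$, and $\Delta\delta_u(y)<0$. Since $\delta_u\geq0$, Lemma~\ref{descent}(i) gives the claim. Part (ii) follows. By (i), the stabilizer of $y$ injects into the group of automorphisms of the special fiber fixing $y$, which is profinite by stability. The image is closed: by (ii), a Cauchy sequence converges in operator norm on $\OO(X_S)$ for every ball $S$ about $y$.
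\end{proof}

We shall use the following consequence of (ii) and~\eqref{valuation}. On a given finite subtree, $\delta_u$, $L_u$ and $\Phi_u$ are locally constant functions of the elliptic element $u\neq1$.

\subsection{Admissibility and ends}

\begin{prop}\label{admissible}
If $H^1_c(X,\Ql)$ is an admissible representation of $G$, then $G$ is transitive on $\Ends T$.
\end{prop}

\begin{proof}
The topological cohomology $H^1_c(T,\Ql)$ injects into $H^1_c(X,\Ql)$. It is the space of locally constant functions on $\Ends T$ modulo constants. Hence a compact open subgroup of $G$ has finitely many orbits on $\Ends T$. So there are finitely many $G$-orbits, and they are closed. A cocompact tree with more than two ends has infinitely many, so some orbit $O$ is infinite.

Let $\xi$ be any end and $y$ a vertex. By cocompactness there are $g_n\in G$ with $g_ny\to\xi$. After passing to a subsequence, $g_n^{-1}y$ tends to an end $\eta$. Then $g_n\zeta\to\xi$ for every end $\zeta\neq\eta$. Taking $\zeta\in O$ shows that $\xi\in O$.
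\end{proof}

\subsection{The stabilizer of an end}
From now until the end of \S\ref{period} we assume that $G$ is transitive on $\Ends T$. Fix an end $\xi$, and let $P$ be its stabilizer in $G$. Every vertex $y$ has a {\em parent} $y^+$, its neighbor in the direction of $\xi$. Its other neighbors are its {\em children}. Let $e_y=[y,y^+)$; these half-open edges partition $T$. Call $y$ a {\em core} vertex if some end lies below it.

Let $P_y$ be the stabilizer of $y$ in $P$, and put $n(y)=[P_{y^+}:P_y]$. The union $P^0$ of the $P_y$ is a normal subgroup of $P$.

\begin{lemma}\label{parabolic}
\mbox{}
\begin{itemize}
\item[(i)] $P$ has finitely many orbits on vertices. The map $y\mapsto y^+$ on the set of orbits has exactly one cycle, and the product of the $n(y)$ over this cycle is greater than $1$.
\item[(ii)] For a core vertex $y$, the group $P_y$ is transitive on the core children of $y$ and on the ends below $y$. Hence $P^0$ is transitive on $\Ends T\smallsetminus\{\xi\}$, and every $P_y$ is infinite.
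\item[(iii)] Some $\gamma\in P$ translates a line of $T$ towards $\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
By Baire's theorem, the orbits of the stabilizer $G_y$ on the compact space $\Ends T=G/P$ are open. So $G_y\backslash G/P$ is finite, and $P$ has finitely many orbits on vertices. There is exactly one cycle because any two vertices have a common ancestor. The existence of the cycle gives (iii).

The orbit of a core vertex is in the image of every iterate of the parent map, so it lies on the cycle. The parent map is injective on the cycle. Thus any two core children of $y$ are conjugate under $P$, and hence under $P_y$. Induction and compactness give (ii). For core $y$, it follows that $n(y)$ is the number of core children of $y^+$. These numbers are not all $1$, since $T$ has more than two ends.
\end{proof}

\section{An averaged Riemann-Hurwitz formula}\label{average}

\subsection{Mass transport}
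Let $\VV$ be a set of representatives for the $P$-orbits of vertices, and let $\mu_y$ be the Haar probability measure on $P_y$. Since $P_y$ is infinite, the identity has measure zero, and we omit it from all integrals. Let $A(u,y)$ be a function of a vertex $y$ and an element $u\in P_y$, which is integrable in $u$ and satisfies $A(gug^{-1},gy)=A(u,y)$ for $g\in P$. Put
$$\EE[A]=\sum_{y\in\VV}\int_{P_y}A(u,y)\,d\mu_y(u).$$

\begin{lemma}\label{transport}
We have $\EE\bigl[\sum_zA(u,z)\bigr]=\EE[A]$, where $z$ runs over the children of $y$ fixed by $u$. Moreover $\EE[L_u(y)]\leq0$.
\end{lemma}

\begin{proof}
The $P_y$-orbit of a child $z$ has $n(z)$ elements, and each contributes $n(z)^{-1}\int A(u,z)\,d\mu_z$. As $y$ runs over $\VV$, these orbits correspond bijectively to the $P$-orbits of vertices. This proves the first claim. It also shows that $\sum_{y\in\VV}c_y=\#\VV$, where $c_y$ is the number of $P_y$-orbits of children of $y$.

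The integral of $L_u(y)$ over $P_y$ is the Euler characteristic of $\XX_y^\circ/P_y$. This curve has $1+c_y$ punctures, so its Euler characteristic is at most $1-c_y$. Now sum over $\VV$.
\end{proof}

For a continuous piecewise affine function $\phi$ on $[0,\infty)$, put
$$I(\phi)=\EE\Bigl[\int_{e_y}(\phi\circ\delta_u)'\,\delta_u'\Bigr],$$
where derivatives and the integral are taken with respect to arc length.

\begin{prop}\label{RH}
If $\phi$ has compact support, then
$$\EE\Bigl[\sum_{z\in e_y}\phi(\delta_u(z))\,\Phi_u(z)\Bigr]=I(\phi)+\EE\bigl[\phi(\delta_u(y))\,L_u(y)\bigr].$$
\end{prop}

\begin{proof}
All integrands below vanish for $u$ near $1$ and are locally constant elsewhere, so they are integrable. Write $s_u(y,z)$ for the slope of $\delta_u$ at $y$ in the direction of a neighbor $z$. Integration by parts on one edge gives
\begin{multline*}
\int_{e_y}(\phi\circ\delta_u)'\delta_u'+\sum_{z\in(y,y^+)}\phi(\delta_u(z))\Delta\delta_u(z)\\
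+\phi(\delta_u(y))s_u(y,y^+)+\phi(\delta_u(y^+))s_u(y^+,y)=0.
\end{multline*}
Apply $\EE$. By Lemma~\ref{transport}, the last term may be replaced by $\phi(\delta_u(y))\sum_zs_u(y,z)$, with $z$ running over the fixed children of $y$. The slope towards any other child is zero. We obtain
$$I(\phi)+\EE\Bigl[\sum_{z\in e_y}\phi(\delta_u(z))\Delta\delta_u(z)\Bigr]=0,$$
and Prop.~\ref{lefschetz} finishes the proof.
\end{proof}

\subsection{Fixed points}

\begin{prop}\label{free}
The group $P^0$ acts freely on $X(C)$. In particular, for $u\in P^0\smallsetminus\{1\}$, the function $\delta_u$ is linear on every edge, and $\Delta\delta_u=-K$ wherever $\delta_u>0$. If $\phi(0)=0$ and $\phi$ is eventually constant, then
\begin{equation}\label{energy}
I(\phi)=\EE\bigl[\phi(\delta_u(y))K(y)\bigr].
\end{equation}
\end{prop}

\begin{proof}
Let $\phi_j$ equal $1$ on $[0,j]$, equal $0$ on $[j+1,\infty)$, and be affine in between. Then $I(\phi_j)\leq0$. By Prop.~\ref{RH}, the two nonnegative numbers
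$$\EE\Bigl[\sum_{z\in e_y}\phi_j(\delta_u(z))\Phi_u(z)\Bigr]\qquad\text{and}\qquad-I(\phi_j)$$
have sum $\EE[\phi_j(\delta_u(y))L_u(y)]$. By bounded convergence this sum tends to $\EE[L_u(y)]\leq0$. So both numbers tend to $0$. The first is nondecreasing in $j$, and therefore vanishes for all $j$. Thus $\Phi_u=0$ on $e_y$ for almost all $u\in P_y$, and by local constancy for all $u\neq1$ in $P_y$. An element of $P^0$ with a fixed point over $e_y$ belongs to $P_y$. This proves that the action is free.

For~\eqref{energy}, apply Prop.~\ref{RH} to $\phi\phi_j$. For large $j$ we have $I(\phi\phi_j)=I(\phi)+\phi(\infty)I(\phi_j)$, which tends to $I(\phi)$. Finally, $L_u(y)=-K(y)$ whenever $\phi(\delta_u(y))\neq0$.
\end{proof}

\subsection{A uniform bound for the slopes}
For $r\geq0$, the set $P_y(r)=\{u\in P_y:\delta_u(y)>r\}$ is an open subgroup of $P_y$. Put
$$m_y(r)=\mu_y(P_y(r)),\qquad m(r)=\sum_{y\in\VV}m_y(r).$$
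The letters $c,c',\dots$ denote positive constants, independent of $u$, $r$ and $t$.

\begin{lemma}\label{tail}
For all $r\geq0$ and $t>0$ we have $m(r+t)\leq c\,t^{-2}m(r)$.
\end{lemma}

\begin{proof}
Take $\phi(x)=\min(\max(x-r,0),t)$. Let $a(y)$ be the norm of $u\mapsto\phi(\delta_u(y))$ in $L^2(P_y,\mu_y)$. It depends only on the $P$-orbit of $y$. Put $a^2=\sum_{y\in\VV}a(y)^2$. By~\eqref{energy} and the Cauchy-Schwarz inequality,
\begin{equation}\label{upper}
I(\phi)\leq c\,a\,m(r)^{1/2}.
\end{equation}

If $\phi(\delta_u(y^+))\neq0$, then $u$ fixes $y$. So the norm of $u\mapsto\phi(\delta_u(y^+))$ in $L^2(P_y,\mu_y)$ is $n(y)^{1/2}a(y^+)$. Since $\phi'$ takes only the values $0$ and $1$, the integrand in $I(\phi)$ is the square of $(\phi\circ\delta_u)'$. The triangle inequality in $L^2$ therefore gives
$$\bigl|a(y)-n(y)^{1/2}a(y^+)\bigr|\leq c\,I(\phi)^{1/2}.$$
Go once around the cycle of Lemma~\ref{parabolic}(i). As the product of the $n(y)$ exceeds $1$, we find $a(y)\leq c'I(\phi)^{1/2}$ on the cycle. The same inequality then bounds $a(y)$ on the finitely many other orbits. Thus $a^2\leq c\,I(\phi)$, and~\eqref{upper} gives $a^2\leq c\,m(r)$. On the other hand $a^2\geq t^2m(r+t)$.
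\end{proof}

The lemma is a statement about most elements. The group law turns it into a statement about all of them.

\begin{Theorem}\label{lipschitz}
The slopes of $\delta_u$ are bounded on $T$, uniformly for $u\in P^0\smallsetminus\{1\}$.
\end{Theorem}

\begin{proof}
For $A\geq1$, call a pair $(y,r)$ {\em $A$-good} if $m(r+A)\leq A\,m_y(r)$. We first prove the following claim. Given $A$ and an integer $d$, there is $A'$ such that, whenever $(y,r)$ is $A$-good and $r\geq A'$,
\begin{equation}\label{inclusion}
P_y(r)\subset P_z(r-A')\quad\text{for all vertices $z$ within $d$ edges of $y$.}
\end{equation}

Let $W$ be the set of these vertices. Its size is bounded in terms of $d$, and so are the ratios of the measures $\mu_y$ and $\mu_z$ on $P_y\cap P_z$ for $z\in W$. By Lemma~\ref{tail}, the proportion of $u\in P_y(r)$ with $\delta_u(z)>r+A+t$ for some $z\in W$ is at most $c_dAt^{-2}$. So there is $t_1$, depending only on $A$ and $d$, such that more than half of the elements $u\in P_y(r)$ satisfy $\delta_u\leq r+t_1$ on $W$.

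For such $u$, the function $\psi=r+t_1-\delta_u$ is nonnegative on $W$ and linear on edges, and $\psi(y)<t_1$. Suppose that $z$ is fewer than $d$ edges from $y$ and that $\delta_u(z)>0$. Then $\Delta\psi(z)=K(z)$, which forces $\psi(z')\leq c(\psi(z)+1)$ for every neighbor $z'$ of $z$. By induction on the distance from $y$, we get $\psi\leq t_2$ on $W$, with $t_2$ depending only on $A$ and $d$, provided that $r>t_2$. (This proviso keeps $\delta_u$ positive during the induction.) Put $A'=t_2+1$. The subgroup $P_y(r)\cap\bigcap_{z\in W}P_z(r-A')$ then has more than half the measure of $P_y(r)$, so it is all of $P_y(r)$. This proves the claim.

For each $r$, some $y\in\VV$ has $m_y(r)\geq m(r)/\#\VV$, so that $(y,r)$ is $\#\VV$-good. Apply the claim with $d$ equal to the diameter of $\VV$. It gives $m_z(r-A')\geq c\,m(r)$ for all $z\in\VV$ and all $r\geq A'$. Hence there is one $A$ for which {\em every} pair is $A$-good. Apply the claim again, with this $A$ and $d=1$. It shows that $\delta_u(y)-\delta_u(z)$ is bounded above for adjacent vertices $y$ and $z$.
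\end{proof}

\section{Construction of the vector fields}\label{fields}

\subsection{An abelian normal subgroup}

\begin{prop}\label{abelian}
There is an abelian subgroup $N\subset P^0$, normal in $P$, which contains a sequence of elements $u_n\neq1$ tending to $1$.
\end{prop}

\begin{proof}
Let $z_0,z_1,\dots$ be the vertices of a ray tending to $\xi$. For $u\in P^0$ put
$$\alpha(u)=\liminf_{j\to\infty}\delta_u(z_j)/j.$$
This does not depend on the ray, so it is invariant under conjugation by $P$. By~\eqref{valuation},
$$\alpha(uu')\geq\min(\alpha(u),\alpha(u')),\qquad\alpha([u,u'])\geq\alpha(u)+\alpha(u').$$
By Thm.~\ref{lipschitz}, the supremum $\alpha_0$ of $\alpha$ on $P^0\smallsetminus\{1\}$ is finite.

We show that $\alpha_0>0$. The group $G$ is not discrete, and it acts faithfully on the special fiber. So for arbitrarily large $d$ there are $g_d\in G$ and vertices $x_d,y_d$, which are $d$ edges apart, with the following property: $g_d$ acts trivially on all components fewer than $d$ edges from $x_d$, and nontrivially on $\XX_{y_d}$. Note that $g_d$ fixes $y_d$. After conjugating and passing to a subsequence, $y_d$ is a fixed vertex $y$, the $x_d$ tend to an end, and the $g_d$ tend to some $u\in G_y$ which is nontrivial on $\XX_y$. After a further conjugation the end is $\xi$. Take $z_0=y$. Then $u$ acts trivially on all components fewer than $j$ edges from $z_j$. By Prop.~\ref{topology}(i), $\alpha(u)>0$.

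Put $N=\{u\in P^0:\alpha(u)>\alpha_0/2\}$. This is a nontrivial normal subgroup of $P$. Its commutators have $\alpha>\alpha_0$, so they are trivial. Choose $u\neq1$ in $N$, and put $u_n=\gamma^{-n}u\gamma^n$, with $\gamma$ as in Lemma~\ref{parabolic}. For $y$ on the axis of $\gamma$ we have $\delta_{u_n}(y)=\delta_u(\gamma^ny)\to\infty$. By Thm.~\ref{lipschitz} the same holds at every vertex, so $u_n\to1$.
\end{proof}

\subsection{Passage to the limit}

\begin{prop}\label{vectorfield}
There is a nowhere vanishing vector field $D$ on $X$ such that the line $C\cdot D$ is stable under $P$.
\end{prop}

\begin{proof}
Fix a vertex $y_0$ and a point $x_0\in X(C)$ over it. Put $\epsilon_n=e^{-\delta_{u_n}(y_0)}$. The functions $\delta_{u_n}$ are linear on edges, with bounded integer slopes. After passing to a subsequence, we may therefore assume that on each finite subtree $\delta_{u_n}-\delta_{u_n}(y_0)$ is eventually independent of $n$.

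Let $S$ be a finite subtree containing $y_0$ in its interior. For large $n$, the automorphism $u_n$ preserves $X_S$, and $u_n^*-1$ has norm $O(\epsilon_n)$ on $\OO(X_S)$. Since $X_S$ is smooth and affinoid, there are functions $f_i$ and vector fields $\theta_i$ on it with $\sum\theta_i(f_i)=1$. Put
$$w_n^S=\sum_i(u_n^*f_i-f_i)\,\theta_i.$$
For each $f\in\OO(X_S)$ we claim that
\begin{equation}\label{taylor}
u_n^*f-f=w_n^S(f)+O(\epsilon_n^2).
\end{equation}
Indeed, in dimension one we have $df=\sum\theta_i(f)\,df_i$. So the element
$$1\otimes f-f\otimes1-\sum_i(\theta_i(f)\otimes1)(1\otimes f_i-f_i\otimes1)$$
lies in the square of the ideal of the diagonal of $X_S\times X_S$. The homomorphism $a\otimes b\mapsto a\,u_n^*b$ sends each element of that ideal to $O(\epsilon_n)$, and~\eqref{taylor} follows. It follows in turn that $w_n^{S'}-w_n^S=O(\epsilon_n^2)$ on $X_S$ whenever $S\subset S'$.

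At each vertex $y$ of $S$, choose a parameter which is a quotient of elements of $\OO(X_S)$. The estimate~\eqref{taylor} holds for it at $y$. Hence $\rho_{w_n^S}(y)=\delta_{u_n}(y)$ for large $n$. On each edge, $\rho_{w_n^S}$ is concave and $\delta_{u_n}$ is linear. So at an interior vertex of $S$, each outgoing slope of $\rho_{w_n^S}$ is at least the corresponding slope of $\delta_{u_n}$. But $\Delta\rho_{w_n^S}\leq-K=\Delta\delta_{u_n}$. Thus equality holds throughout. Let $S^\circ$ be the subtree spanned by the interior vertices of $S$. We have shown that, for large $n$, the field $w_n^S$ has no zeros on $X_{S^\circ}$, and $\rho_{w_n^S}=\delta_{u_n}$ on $S^\circ$. In particular $|w_n^S/w_{n'}^S|=\epsilon_n/\epsilon_{n'}$ on $X_{S^\circ}$ for large $n$ and $n'$.

Fix one such subtree $S_0$, and choose $\lambda_n\in C^\times$ so that the tangent vector $\lambda_n^{-1}w_n^{S_0}(x_0)$ does not depend on $n$. Then $|\lambda_n|$ is proportional to $\epsilon_n$. Put $D_n^S=\lambda_n^{-1}w_n^S$. These fields are bounded on $X_S$, and $D_n^{S'}-D_n^S\to0$ there. Given $S$ and $R$, take $S'$ so large that Lemma~\ref{descent}(ii) applies to $S\subset S'^\circ$. The function $h=D_n^{S'}/D_{n'}^{S'}$ has absolute value $1$ on $X_{S'^\circ}$, and $h(x_0)\to1$ as $n,n'\to\infty$. The lemma gives $|h-h(x_0)|\leq e^{-R}$ on $X_S$. Since $R$ is arbitrary, $(D_n^S)_n$ is a Cauchy sequence. The limits glue to a nowhere vanishing vector field $D$ on $X$, with
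$$D(f)=\lim_{n\to\infty}\lambda_n^{-1}(u_n^*f-f).$$

As $N$ is abelian, this formula shows that $D$ is $N$-invariant. As $N$ is normal in $P$, so is $gD$ for every $g\in P$. The function $gD/D$ therefore takes a single value at the points $u_nx_0$. These points tend to $x_0$, and differ from it by Prop.~\ref{free}. Hence $gD/D$ is constant.
\end{proof}

\subsection{Units attached to pairs of ends}
For an end $\eta=g\xi$, put $D_\eta=gD$. This is well defined up to a scalar. For $\eta\neq\xi$, put $f_\eta=D_\eta/D_\xi\in\OO(X)^\times$. The model to keep in mind is $X=\Omega_F$ and $\xi=\infty$, where $D_\xi=d/dx$ and $f_\eta=(x-\eta)^2$.

\begin{prop}\label{units}
The function $v(f_\eta)$ is constant on every edge outside the line joining $\xi$ to $\eta$. On that line it increases towards $\eta$ with constant positive slope.
\end{prop}

\begin{proof}
Let $s(y)$ be the slope of $\rho_D$ on $e_y$ in the direction of $\xi$. It depends only on the $P$-orbit of $y$. By~\eqref{slope},
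$$s(y)=\sum_{z^+=y}s(z)-K(y).$$
If $y$ is not a core vertex, this recursion determines $s(y)$ from the finite tree below $y$, and shows that $s(y)<0$. Choose a core vertex $z$ for which $s(z)$ is least. The recursion at $z^+$ gives $n(z)s(z)>s(z^+)\geq s(z)$, so $s(z)>0$. Thus $s$ is positive at all core vertices. The same applies with $\eta$ in place of $\xi$. Hence $v(f_\eta)=\rho_{D_\eta}-\rho_{D_\xi}$ is strictly increasing along the line from $\xi$ to $\eta$.

Let $e$ be an edge outside this line, so that $\xi$ and $\eta$ lie on the same side of $e$. If the other side is finite, the recursion shows that $\rho_{D_\xi}$ and $\rho_{D_\eta}$ have the same slope on $e$. Otherwise, apply Lemma~\ref{parabolic}(ii) to an end on the other side. It gives an element of $G$ which fixes $e$ and carries $\xi$ to $\eta$, so the slopes again agree. Finally, the slope along the line is constant because $\Delta v(f_\eta)=0$.
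\end{proof}

\section{Construction of the period map}\label{period}

\subsection{An algebraic function field}
Let $\mathcal K$ be the field of meromorphic functions on $X$ generated over $C$ by the $f_\eta$. It contains all ratios $D_\eta/D_{\eta'}$, so it is stable under $G$. The next proof is a dimension count of the kind introduced by Siegel.

\begin{prop}
The field $\mathcal K$ is finitely generated of transcendence degree one over $C$.
\end{prop}

\begin{proof}
Fix one of the functions $f=f_\eta$. Let $d$ be the slope of $v(f)$ on the line from $\xi$ to $\eta$, and let $z$ be the point of that line where $v(f)=0$. Let $\mathcal R_j$ be the space of $h\in\OO(X)$ for which $|h|/\max(1,|f|)^j$ is bounded. Then $\mathcal R=\bigcup_j\mathcal R_j$ is a ring. By Prop.~\ref{units}, it contains $f_{\eta'}$ for every $\eta'\neq\xi$.

Let $h\in\mathcal R_j$ be nonzero. The function $\psi=v(h)+j\max(0,-v(f))$ is bounded below on $T$, and
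$$\Delta\psi=jd\,[z]-\tau_*\dv h.$$
By Lemma~\ref{descent}(i), $\psi$ has no negative slope in a direction leading away from $z$. Summing $\Delta\psi$ over a large finite subtree, we find that $h$ has at most $jd$ zeros, counted with multiplicity. Therefore $\dim\mathcal R_j\leq jd+1$.

Suppose that $h_1,\dots,h_r\in\mathcal R_i$ are linearly independent over $C(f)$. The products $h_af^b$ with $0\leq b\leq j$ show that $r(j+1)\leq(i+j)d+1$ for all $j$. Thus $r\leq d$. So the domain $C(f)\cdot\mathcal R$ is a finite field extension of $C(f)$, and it contains $\mathcal K$.
\end{proof}

If $C$ has characteristic $p$ and every element of $\mathcal K$ has zero differential on $X$, then every element of $\mathcal K$ is the $p$th power of a meromorphic function. In that case we replace $\mathcal K$ by $\mathcal K^{1/p}$, which is again stable under $G$. This can be done only finitely often, since slopes are integers and $d\neq0$.

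Let $Z$ be the smooth projective curve with function field $\mathcal K$. We obtain an action of $G$ on $Z$ and a $G$-equivariant morphism
$$\pi\colon X\to Z^{\an}$$
whose differential is not identically zero. Being a nonconstant morphism of smooth connected curves without boundary, $\pi$ is quasi-finite and flat, hence open~\cite[\S\S3.1--3.2]{Ber93}.

\subsection{The image of the ends}

\begin{prop}\label{finite}
The curve $Z$ is a projective line. There is a $G$-equivariant homeomorphism $\iota$ from $\Ends T$ onto a subset $\Lambda\subset Z(C)$ such that $\pi$ is a finite \'etale covering of $Z^{\an}\smallsetminus\Lambda$.
\end{prop}

\begin{proof}
The space $\overline X=X\cup\Ends T$ is compact. An end $\eta$ has a basis of neighborhoods whose traces on $X$ are the preimages of half-trees, and these traces are connected. If $\eta\neq\xi$, then $|f_\eta|$ tends to $0$ uniformly as the neighborhoods shrink. For small $r$, the locus $|f_\eta|\leq r$ in $Z^{\an}$ is a disjoint union of discs, which shrink to the zeros of $f_\eta$ as $r\to0$. Hence $\pi(x)$ tends to a single zero $\iota(\eta)$ of $f_\eta$ as $x\to\eta$. For the end $\xi$ we use $1/f_\eta$ in the same way.

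Thus $\pi$ extends to a continuous equivariant map $\overline X\to Z^{\an}$. The map $\iota$ is injective, since $|f_\eta|$ is bounded away from $0$ near every end other than $\eta$. Its image $\Lambda$ does not meet $\pi(X)$, since the $f_\eta$ are units on $X$.

By compactness of $\overline X$, the map $\pi\colon X\to Z^{\an}\smallsetminus\Lambda$ is topologically proper. Being quasi-finite and without boundary, it is finite. Its image is open and closed. Its target is connected, because $\Lambda$ consists of classical points. So it is surjective.

The ramification locus of $\pi$ is a closed discrete $G$-stable set of classical points. Every orbit of $P_y$ in $X(C)$ is relatively compact, and is infinite by Prop.~\ref{free}. So the ramification locus is empty. Finally, $P$ fixes $\iota(\xi)$ and has an infinite orbit on $\Lambda$. A pointed curve of positive genus has only finitely many automorphisms, so $Z$ has genus zero.
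\end{proof}

\subsection{The local field}

\begin{prop}\label{localfield}
For a suitable coordinate on $Z$, there is a local field $F\subset C$ with $\Lambda=\PP^1(F)$. The homomorphism $G\to\Aut Z$ is continuous and has finite kernel, and its image lies between $\PSL_2(F)$ and $\PGL_2(F)$.
\end{prop}

\begin{proof}
The homomorphism is continuous because the action on $\Lambda$ is. Its kernel consists of deck transformations of $\pi$, so it is finite. Choose a coordinate $x$ such that $\iota(\xi)=\infty$, the other end of the axis of $\gamma$ maps to $0$, and $1\in\Lambda$. Then $\gamma$ acts by $x\mapsto\lambda x$ with $|\lambda|>1$. The set $V=\Lambda\smallsetminus\{\infty\}$ is closed in $C$ and locally compact, and $\lambda V=V$.

Let $w\in V$. By Lemma~\ref{parabolic}(ii), some $g\in P^0$ acts by $x\mapsto ax+w$. Let $y$ be a vertex on the axis of $\gamma$. For large $n$, the element $\gamma^{-n}g\gamma^n$ lies in the compact group $P_y$, and it acts by $x\mapsto ax+\lambda^{-n}w$. A limit point of this sequence acts by $x\mapsto ax$. Hence translation by $w$ is in the image of $G$, and so $V$ is an additive group.

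Since $G$ is doubly transitive on $\Lambda$, one of its elements exchanges $0$ and $\infty$. So $V\smallsetminus\{0\}$ is stable under a map $x\mapsto c/x$. By Lemma~\ref{hua}, $V$ is a local field $F$. The image of $G$ preserves $\PP^1(F)$, so it lies in $\PGL_2(F)$. It contains the translations by $F$ and their conjugates under $x\mapsto c/x$, and these generate $\PSL_2(F)$.
\end{proof}

\section{Realization in the Lubin-Tate tower}\label{realization}

We now have a finite \'etale covering $X\to\Omega_F$ to which every element of $\SL_2(F)$ lifts. If the lifts formed an action of $\SL_2(F)$, we could conclude as in~\cite[\S7.3]{SW}. A priori they form only a finite extension of $\SL_2(F)$, which might be metaplectic. We give an argument which does not need the extension to split.

\subsection{The Lubin-Tate curve at infinite level}
Let $\varpi$ be a uniformizer of $F$, let $\mathbf F_q$ be its residue field, and let $k=\overline{\mathbf F}_q$. We regard perfectoid spaces as diamonds, so that they are identified with their tilts. We use the following known facts.

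\begin{itemize}
\item[(a)] The formal spectrum of $k[[x^{1/q^\infty}]]$, viewed as the universal cover of the formal $\OO_F$-module of height two, is an $F$-vector space on which $\varpi$ acts by $x\mapsto x^{q^2}$. Thus $\SL_2(F)$ acts on $k[[x_1^{1/q^\infty},x_2^{1/q^\infty}]]$. It fixes a nonzero element $t$, the determinant. Let $\MM$ be the locus $t\neq0$ in the adic spectrum of this ring, a perfectoid space over $k((t^{1/q^\infty}))$. Then $M$ is the base change of $\MM$ to $C^\flat$~\cite[\S2]{W16}, and $\MM$ is geometrically connected~\cite{Str}.
\item[(b)] The map $M\to\Omega_F$ is an $\SL_2(F)$-equivariant pro-\'etale $B^1$-torsor~\cite{FGL,SW}.
\item[(c)] Let $\mathbf D^*$ be the perfectoid punctured open disc over $C^\flat$. Then $x_1\colon M\to\mathbf D^*$ is a pro-\'etale torsor under the unipotent subgroup $U\cong F$ which fixes $x_1$. Indeed, $x_1$ and $x_2$ are sections of the bundle $\OO(1/2)$ on the Fargues-Fontaine curve, and $t=x_1\wedge x_2$. A nonzero section $x_1$ gives an exact sequence $0\to\OO\to\OO(1/2)\to\OO(1)\to0$. The possible $x_2$ are the lifts of $t$, and they form a pro-\'etale torsor under $H^0(\OO)=F$; see~\cite[\S II.2]{FS}.
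\item[(d)] A finite \'etale covering of $\mathbf D^*$ which is isomorphic to its pullback by $x\mapsto x^{q^2}$ comes from a finite \'etale algebra over $\mathbf F_{q^2}((x))$. This is Drinfeld's lemma, in the form of the geometric simple connectedness of the Fargues-Fontaine curve attached to $\mathbf F_{q^2}((x))$; see~\cite[\S8.6]{FF} and~\cite[\S4.3]{Ked}.
\end{itemize}

By geometric connectedness, the image of $\pi_1(M)$ in $\pi_1(\MM)$ is the kernel of the map to the absolute Galois group of $k((t))$. Here $\pi_1$ classifies finite \'etale coverings. In particular, a finite \'etale covering or torsor over $\MM$ which splits over $M$ comes from $k((t))$, and so its isomorphism class is fixed by $\SL_2(F)$.

\subsection{Coverings of the half-plane}

\begin{prop}\label{coverings}
Let $X\to\Omega_F$ be a connected finite \'etale covering. Let $\widetilde G\to\SL_2(F)$ be a continuous open surjection of locally compact groups with finite kernel. If $\widetilde G$ acts continuously on $X$, compatibly with the action of $\SL_2(F)$ on $\Omega_F$, then $X\cong\Sigma_H$ over $\Omega_F$ for some open subgroup $H\subset B^1$.
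\end{prop}

\begin{proof}
By (b), it suffices to show that the covering $X_M=X\times_{\Omega_F}M$ of $M$ is split. Its sections then form a finite transitive $B^1$-set $B^1/H$, and $X=M/H$. The group $\widetilde G$ acts on $X_M$, so $X_M$ is isomorphic to each of its translates under $\SL_2(F)$.

{\em Descent to the disc.} Let $a$ be whichever of the matrices $\mathrm{diag}(\varpi,\varpi^{-1})^{\pm1}$ contracts $U$ under conjugation, and let $\tilde a\in\widetilde G$ be a lift. Some compact open subgroup of $\widetilde G$ maps isomorphically onto an open subgroup of $\SL_2(F)$. This gives a continuous homomorphic section $\sigma$ over a small open subgroup of $U$, satisfying $\sigma(aua^{-1})=\tilde a\sigma(u)\tilde a^{-1}$. The formula $\sigma(u)=\tilde a^{-n}\sigma(a^nua^{-n})\tilde a^n$, for large $n$, extends it to all of $U$. Thus $U$ acts continuously on $X_M$, and $\tilde a$ normalizes this action.

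By (c) and descent of finite \'etale maps~\cite[\S9]{Sch}, $X_M$ is the pullback of a covering of $\mathbf D^*$. The element $\tilde a$ shows that (d) applies to this covering. So $X_M$ is the pullback by $x_1$ of a finite \'etale $k((x))$-algebra. Translating by an element of $\SL_2(F)$, we see that it is also the pullback of the same algebra by $x_2$. Let $L/k((x))$ be the splitting field of this algebra, with Galois group $Q$. We must show that $Q=1$.

{\em Independence of $x_1$ and $x_2$.} The two pullbacks of $L$ give a homomorphism $\pi_1(\MM)\to Q\times Q$. It is surjective. To see this, consider the point of $\MM$ given by the monomial valuation with $v(x_1)=1$ and $v(x_2)=\sqrt2$. Its residue field is the completed perfection of a complete field with value group $\Z+\Z\sqrt2$. The extension $L/k((x))$ is totally ramified. So over this complete field, a compositum of the two copies of $L$ has ramification index at least $(\#Q)^2$, as required.

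{\em The group $Q$ is abelian.} Let $\Pi$ be the image of $\pi_1(M)$ in $Q\times Q$. It is a normal subgroup. An element of $\pi_1(M)$ has trivial image in either factor exactly when it acts trivially on the fiber of $X_M$. So $\Pi$ meets $Q\times1$ and $1\times Q$ trivially, and is therefore central. Let $Q_0\subset Q$ be its first projection. The covering $x_1^*L^{Q_0}$ splits over $M$, so it is isomorphic to its translate $x_2^*L^{Q_0}$. But the fiber product of these two coverings is connected, by the previous step. Hence they have degree one. Thus $Q=Q_0$, which is abelian.

{\em The group $Q$ is trivial.} A character $\chi\colon Q\to\mathbf Q/\Z$ gives a class $x_1^*\chi\in H^1(\MM,\mathbf Q/\Z)$. The restrictions of these classes to $M$ are exactly the characters of the monodromy group of $X_M$. The group $\SL_2(F)$ permutes this finite set. It does so trivially, since it has no proper subgroup of finite index. Hence, for $g\in\SL_2(F)$, the class $g^*x_1^*\chi-x_1^*\chi$ vanishes on $M$, and is therefore fixed by $\SL_2(F)$. The cocycle $g\mapsto g^*x_1^*\chi-x_1^*\chi$ is thus a homomorphism. It is zero, since $\SL_2(F)$ is perfect. In particular $x_1^*\chi=x_2^*\chi$. As $\pi_1(\MM)\to Q\times Q$ is surjective, $\chi=0$.
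\end{proof}

\subsection{Conclusion of proof of main theorem}
The implication (i)$\Rightarrow$(ii) is Prop.~\ref{admissible}.

Assume (ii). Props.~\ref{finite} and~\ref{localfield} give the field $F$, the covering $X\to\Omega_F$, and the assertion about the image of $G$. The group $\widetilde G=G\times_{\PGL_2(F)}\SL_2(F)$ is locally compact and $\sigma$-compact, and it maps onto $\SL_2(F)$ with finite kernel. This map is open by the open mapping theorem. Prop.~\ref{coverings} now gives (iii).

Assume (iii). The group of deck transformations of $\Sigma_H\to\Omega_F$ is finite. So the elements of $\SL_2(F)$ whose action on $\Sigma_H$ lies in $G$ form a subgroup of finite index, which must be all of $\SL_2(F)$. Thus (i) follows from the admissibility of $H^1_c(\Sigma_H,\Ql)$ under $\SL_2(F)$. This proves Thm.~\ref{main}. \qed

\begin{proof}[Proof of Cor.~\ref{groups}]
The given tree and $T$ are both equivariantly quasi-isometric to $G$, so their sets of ends are isomorphic as $G$-sets. Since the action on $X$ is proper, the map $G\to\Aut X$ has compact kernel and closed image. Apply Thm.~\ref{main} to this image.
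\end{proof}

\begin{proof}[Proof of Cor.~\ref{typeI}]
Let $T'\subset T$ be the union of all lines. The group $\Aut X$ contains the fundamental group of $Y^{\an}$, a discrete cocompact free group of rank at least two. So its image in $\Aut T'$ is closed and non-amenable, and acts minimally. Caprace, Kalantar and Monod~\cite[Cor.~D]{CKM} proved that such a group, if it is of type~I, is doubly transitive on the ends. The type~I property passes to quotients. So if $\Aut X$ is of type~I, then condition (ii) of Thm.~\ref{main} holds.
\end{proof}

\section{Appendix: On additive groups stable under inversion}\label{appendix}

The following lemma is an application of Hua's identity, as in the theory of Moufang sets; compare~\cite{CDM}.

\begin{lemma}\label{hua}
Let $V\subset C$ be a closed, locally compact additive subgroup containing $1$. Suppose that $\lambda V=V$ for some $\lambda$ with $|\lambda|>1$, and that $V\smallsetminus\{0\}$ is stable under $j(x)=c/x$ for some $c\in C^\times$. Then $V$ is a local field.
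\end{lemma}

\begin{proof}
Let $F=\{x\in C:xV\subset V\}$. This is a closed subring of $C$ contained in $V$. It contains $\lambda^{-1}$, so it is locally compact and not discrete. For nonzero $a,b\in V$ with $ab\neq c$, Hua's identity reads
$$j\bigl(j(a)+j(j(b)-a)\bigr)=a-a^2b/c.$$
Hence $a^2b/c\in V$ for all $a,b\in V$, the excluded cases being obvious. That is, $a^2/c\in F$ for all $a\in V$. Taking $a=1$ and $a=j(1)$ gives $c^{\pm1}\in F$. So $a^2\in F$ for all $a\in V$. If $x\in F$ is nonzero, then $x^{-1}=x\,j(x)^2c^{-2}\in F$. Thus $F$ is a local field, and $V$ is a vector space over it.

If the characteristic is not $2$, then $2a=(a+1)^2-a^2-1$ shows that $V=F$. In characteristic $2$ we have $F\subset V\subset F^{1/2}$ and $[F^{1/2}:F]=2$. So $V$ is one of these two local fields.
\end{proof}

\end{document}
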